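\documentclass{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{defi}[thm]{Definition}
\theoremstyle{remark}
\newtheorem*{rem}{Remark}
\newcommand{\C}{\mathbb{C}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\D}{\mathbb{D}}
\newcommand{\A}{\mathcal{A}}

\title{The Octahedral Inscription Problem}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We show that every continuous embedding of the octahedral graph in the plane passes through the vertices of a square, and of an isosceles trapezoid of every similarity type; the same holds for the grid with nine cells and for the Sierpi\'nski carpet. An area inequality, which can always be arranged, forces two Lagrangian tori to meet in the smooth case, and the resulting trapezoids cannot collapse in a continuous limit.
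\end{abstract}

\section{Introduction}

Let $O$ be the graph formed by the vertices and edges of an octahedron. It is the union of three cycles of length four, which we call its equators. A continuous injective map $O\to\C$ sends the equators to three Jordan curves $\gamma_1,\gamma_2,\gamma_3$ arranged as in a Venn diagram. We impose no regularity on these curves. Each vertex of $O$ lies on only two equators, so
\begin{equation}\label{empty}
\gamma_1\cap\gamma_2\cap\gamma_3=\emptyset.
\end{equation}

\begin{defi}
A subset of $\C$ inscribes a quadrilateral $Q$ if it contains the vertices of a quadrilateral similar to $Q$. A planar continuum topologically inscribes $Q$ if the image of each of its embeddings in $\C$ inscribes $Q$.
\end{defi}

The square peg problem of Toeplitz asks whether the circle topologically inscribes a square. Morales-Fuentes and Villanueva-Segovia \cite{MV1,MV2} raised the same question for other continua. They proved that every embedding of a plane separating continuum, or of a non-degenerate locally connected planar continuum other than the arc and the simple triod, inscribes \emph{some} rectangle. For Jordan curves, Greene and Lobb \cite{GL3} obtained a positive measure set of aspect ratios, which depends on the curve. Results for a prescribed shape all restrict the embedding. For example, they cover smooth curves \cite{GL1,GL2}, curves with a continuous Legendrian lift, including rectifiable ones \cite{AI}, and curves of finite $p$-variation with $p<2$ \cite{LP}; see \cite{Bar} for trapezoids. To our knowledge, no one-dimensional continuum was known to topologically inscribe a square. We show that a graph with six vertices does.

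For $t\in(0,\frac12]$ and $\theta\in(0,\pi)$, a \emph{type $(t,\theta)$ trapezoid} is an isosceles trapezoid whose bases have ratio $t:(1-t)$ and subtend the angle $\theta$ at the point where the diagonals cross. Every isosceles trapezoid has such a type. Rectangles have $t=\frac12$, and the square has type $(\frac12,\frac\pi2)$.

\begin{thm}\label{main}
For every embedding of $O$ in $\C$ and every $(t,\theta)$, the union $\gamma_1\cup\gamma_2\cup\gamma_3$ inscribes a type $(t,\theta)$ trapezoid. It can be chosen so that both ends of one base lie on one of the curves, and the other base has an end on each of the remaining two.
\end{thm}

\begin{cor}
The graph $O$ topologically inscribes every rectangle, and in particular the square.
\end{cor}

\begin{rem}
We do not settle the problem of Toeplitz for the circle. Our argument depends on \eqref{empty}, and it does not place all four vertices on a single curve.
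\end{rem}

The vertices of $O$ can be expanded into trees without affecting the proof. This gives the following more general statement.

\begin{thm}\label{minor}
A finite connected planar graph that has $O$ as a minor topologically inscribes every isosceles trapezoid.
\end{thm}

\begin{cor}\label{examples}
Each of the following spaces topologically inscribes every isosceles trapezoid.
\begin{enumerate}
\item Any finite connected simple planar graph of minimum degree at least four.
\item The grid formed by the edges of a $3\times3$ board.
\item The Sierpi\'nski carpet.
\end{enumerate}
\end{cor}

Our starting point is Naseri Sadr's proof \cite{NS} of Tao's conjecture on four periodic curves \cite{Tao}; see also Valerio \cite{Val}, and the earlier work of Hugelmeyer \cite{Hug} on two disjoint periodic curves. We borrow two ideas from \cite{NS}. The vertices are distributed among curves with no common point, which prevents collapse in the limit, and a condition on weighted areas forces the corresponding Lagrangians to intersect. The Lagrangians of \cite{NS} bound no holomorphic discs. Ours are displaceable tori, so the area relation of that paper has to be replaced by an inequality which excludes bubbling. We show that the smallest bigon of a Venn diagram always satisfies this inequality.

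In place of Floer homology we use Gromov's continuation method \cite{Gro} below the bubbling threshold, in the spirit of Chekanov \cite{Che}. Our discs have boundary on a rotating Lagrangian, like those of Akveld and Salamon \cite{AS}. In the present setting the analysis reduces to classical function theory, and we give it in full.

Section \ref{setting} introduces the tori and the area inequality. Section \ref{discs} proves compactness of the space of discs, and Section \ref{degree} shows that this space is non-empty. In Section \ref{graphs} we approximate a plane graph by smooth curves that satisfy the inequality. The theorems are proved in Section \ref{final}.

\section{Symplectic Setting}\label{setting}

Fix $t\in(0,\frac12]$ and $\theta\in(0,\pi)$. As in \cite{GL2,NS}, give $\C^2$ the form $\omega=t\,dx_1\wedge dy_1+(1-t)\,dx_2\wedge dy_2$. For $(z,w)\in\C^2$ put
\[
c=tz+(1-t)w,\qquad v=z-w,\qquad\text{so that}\qquad z=c+(1-t)v,\qquad w=c-tv.
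\]
The Hamiltonian $\frac12t(1-t)|v|^2$ generates the rotation $\varphi_\theta\colon(c,v)\mapsto(c,e^{i\theta}v)$. If $(\tilde z,\tilde w)=\varphi_\theta(z,w)$, then either the four points $z,\tilde z,w,\tilde w$ coincide, or they form a type $(t,\theta)$ trapezoid with bases $z\tilde z$ and $w\tilde w$.

The signed area of a smooth loop $f$ in $\C$ is
\[
\A(f)=\frac12\int_0^{2\pi}\operatorname{Im}(\bar f\,\partial_sf)\,ds.
\]
It equals the integral over $\C$ of the winding number of $f$. The splitting of $\omega$ in the coordinates $(c,v)$ is expressed by the identities
\begin{equation}\label{split}
\begin{aligned}
t\A(z)+(1-t)\A(w)&=\A(c)+t(1-t)\A(v),\\
t|z'|^2+(1-t)|w'|^2&=|c'|^2+t(1-t)|v'|^2.
\end{aligned}
\end{equation}

We write $|B|$ for the area of a set $B$, and $A(\beta)$ for the area enclosed by a Jordan curve $\beta$. The \emph{faces} of a compact subset of $\C$ are the components of its complement in the Riemann sphere.

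\begin{defi}\label{suitable}
A triple $(\alpha_1,\alpha_2,\beta)$ of smooth Jordan curves is suitable if the following conditions hold.
\begin{enumerate}
\item $\alpha_1\cap\alpha_2\cap\beta=\emptyset$.
\item The set $\alpha_1\cup\alpha_2$ has finitely many faces, each bounded by a Jordan curve.
\item One bounded face $B$ has smooth boundary with two marked points $p\ne q$. The curve $\alpha_1$ contains a neighborhood in $\partial B$ of the closed counterclockwise arc from $p$ to $q$, and $\alpha_2$ contains such a neighborhood of the closed counterclockwise arc from $q$ to $p$.
\item The curve $\beta$ separates $p$ from $q$, and is transverse to the hyperbolic geodesic of $B$ with ends $p$ and $q$.
\item Every bounded face of $\alpha_1\cup\alpha_2$ has area at least $|B|$, and
\begin{equation}\label{area}
t\,|B|<(1-t)\,A(\beta).
\end{equation}
\end{enumerate}
\end{defi}

The third condition implies that $\alpha_1$ and $\alpha_2$ coincide near $p$ and near $q$. A suitable triple determines two Lagrangian tori $L_1=\alpha_1\times\beta$ and $L_2=\alpha_2\times\beta$. The smooth form of our result is the following.

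\begin{thm}\label{smooth}
If $(\alpha_1,\alpha_2,\beta)$ is suitable, then $\varphi_\theta(L_1)\cap L_2\ne\emptyset$.
\end{thm}

\section{Holomorphic Discs with Rotating Boundary}\label{discs}

Fix a suitable triple for this section and the next. Parametrize $\partial B$ counterclockwise by arclength, so that $p$ has parameter $0$, $q$ has parameter $a$, and the period is $b>a$. Choose periodic arclength parametrizations $\alpha_1,\alpha_2,\beta\colon\R\to\C$ such that $\alpha_1$ agrees with that of $\partial B$ near $[0,a]$, and $\alpha_2$ agrees with it near $[a,b]$.

We identify $\R/2\pi\mathbb Z$ with the boundary $S^1$ of the unit disc $\D$ by $\xi=e^{is}$, and work with the H\"older exponent $\nu=\frac17<\frac1{2\pi}$. Let $\mathcal P$ be the space of pairs of loops $(z,w)$ of the form
\[
z(s)=\begin{cases}\alpha_1(\tau(s))&0\le s\le\pi,\\ \alpha_2(\tau(s))&\pi\le s\le2\pi,\end{cases}
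\qquad w(s)=\beta(\sigma(s)).
\]
Here $\tau\in C^\nu([0,2\pi],\R)$ satisfies $\tau(0)=0$, $\tau(\pi)=a$, $\tau(2\pi)=b$, and $\sigma\in C^\nu(S^1,\R)$ is taken modulo integer multiples of the length of $\beta$. Thus $\mathcal P$ is a Banach manifold. Deforming $\tau$ linearly to an increasing function and $\sigma$ to a constant shows that
\begin{equation}\label{wind}
\operatorname{wind}(z,x)=\mathbf 1_B(x)\quad(x\notin\alpha_1\cup\alpha_2),\qquad
\operatorname{wind}(w,x)=0\quad(x\notin\beta).
\end{equation}

\begin{defi}
A function $\chi(s)=s+\psi(s)$ is admissible if $\psi$ is a real trigonometric polynomial and $\chi'>0$. We let $\mathcal M(\chi)$ be the set of $(z,w)\in\mathcal P$ for which
\[
c=tz+(1-t)w\qquad\text{and}\qquad h=e^{-i\chi}(z-w)
\]
extend to continuous functions on $\overline\D$ that are holomorphic on $\D$.
\end{defi}

In other words, $(c,h)$ is a holomorphic disc whose boundary lies on $\varphi_{-\chi(s)}(L_1)$ along the upper semicircle, and on $\varphi_{-\chi(s)}(L_2)$ along the lower one. By the maximum principle,
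\begin{equation}\label{sup}
|h|\le C_0:=\operatorname{diam}(\alpha_1\cup\alpha_2\cup\beta).
\end{equation}
Since $\psi$ is a Laurent polynomial in $\xi$, the function $g=e^{i\chi}=\xi e^{i\psi}$ is holomorphic on $\C\setminus\{0\}$. The formulas
\[
z=c+(1-t)gh,\qquad w=c-tgh
\]
therefore extend $z$ and $w$ holomorphically to $\D\setminus\{0\}$.

\begin{lem}\label{energy}
Every element of $\mathcal M(\chi)$ satisfies
\[
\int_\D\big(|c'|^2+t(1-t)|h'|^2\big)+\frac{t(1-t)}2\int_0^{2\pi}|z-w|^2\chi'\,ds\le t|B|.
\]
\end{lem}

\begin{proof}
Write $f_r(s)=f(re^{is})$ for $0<r<1$. By the argument principle on the annulus $r<|\xi|<1$, the winding numbers of $z_r$ and $w_r$ are almost everywhere bounded above by those in \eqref{wind}. Hence $\A(z_r)\le|B|$ and $\A(w_r)\le0$, and \eqref{split} gives
\[
\A(c_r)+t(1-t)\A(g_rh_r)\le t|B|.
\]
Expanding the second term,
\[
2\A(g_rh_r)=\int_0^{2\pi}|g_r|^2\operatorname{Im}(\bar h_r\,\partial_sh_r)\,ds+\int_0^{2\pi}|h_r|^2\operatorname{Im}(\bar g_r\,\partial_sg_r)\,ds.
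\]
As $r\to1$ we have $|g_r|^2=1+O(1-r)$ and $\operatorname{Im}(\bar g_r\partial_sg_r)\to\chi'$. Also $(1-r)|\partial_sh_r|\to0$ uniformly, by the Cauchy estimates and the uniform continuity of $h$. Consequently
\[
\A(g_rh_r)=\A(h_r)+\frac12\int_0^{2\pi}|z-w|^2\chi'\,ds+o(1).
\]
Since $\A(c_r)$ and $\A(h_r)$ are the integrals of $|c'|^2$ and $|h'|^2$ over $|\xi|<r$, the lemma follows by letting $r\to1$.
\end{proof}

The next lemma excludes bubbling. For $\xi_0\in S^1$, set $D(\xi_0,r)=\{\xi\in\D:|\xi-\xi_0|<r\}$.

\begin{lem}\label{holder}
Let $\mathcal F$ be a family of functions that are continuous on $\overline\D\setminus\{0\}$ and holomorphic on $\D\setminus\{0\}$. Assume that their boundary loops are either all first components of elements of $\mathcal P$, or all second components. Put $G=\alpha_1\cup\alpha_2$ in the first case and $G=\beta$ in the second, and let $\hbar$ be the least area of a bounded face of $G$. Suppose there are $0<E<\hbar$ and $0<r_0\le\frac12$ with
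\[
\int_{D(\xi_0,r_0)}|f'|^2\le E\qquad\text{for all }f\in\mathcal F,\ \xi_0\in S^1.
\]
Then $\mathcal F$ is bounded in $C^{1/(2\pi)}(S^1)$.
\end{lem}

\begin{proof}
Fix a non-constant $f\in\mathcal F$ and $\xi_0\in S^1$; the constants below depend on neither. Abbreviate $D_r=D(\xi_0,r)$. Let $e(r)=\int_{D_r}|f'|^2$, and let $\ell(r)$ be the length of the image of the arc $\D\cap\partial D_r$. This arc has length at most $\pi r$, so the Cauchy--Schwarz inequality gives
\begin{equation}\label{length}
\ell(r)^2\le\pi r\,e'(r)\qquad\text{for almost every }r.
\end{equation}

We first prove equicontinuity. Let $\Delta(x,\rho)$ denote the closed disc with center $x$ and radius $\rho$, and take $\epsilon>0$ with $\pi\epsilon^2<\hbar-E$. There is $\delta\in(0,\epsilon)$ such that, for every $x\in G$ and every face $U$, the set $U\setminus\Delta(x,\epsilon)$ lies in a single component of $U\setminus\Delta(x,\delta)$. To see this, identify $\overline U$ with $\overline\D$ by the Schoenflies theorem. By uniform continuity in both directions, for small $\delta$ the set $\overline U\cap\Delta(x,\delta)$ corresponds to a subset of a small closed round disc $K$, and $K\cap\overline\D$ corresponds to a subset of $\Delta(x,\epsilon)$. The claim follows because $\D\setminus K$ is connected.

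Put $r_1=r_0\exp(-\pi E/\delta^2)$. By \eqref{length}, some $r\in(r_1,r_0)$ has $\ell(r)\le\delta$. Then $f(\partial D_r)\subset G\cup\Delta(x,\delta)$ for some $x\in G$. The set $f(D_r)$ is open and its boundary lies in $f(\partial D_r)$, so it either contains or misses each component of $U\setminus\Delta(x,\delta)$. It is bounded and has area at most $E<\hbar-\pi\epsilon^2$, so it misses $U\setminus\Delta(x,\epsilon)$ for every face $U$. As $G$ has empty interior, it follows that $f(D_r)\subset\Delta(x,\epsilon)$. In particular, $f(\overline{D}_{r_1})$ has diameter at most $2\epsilon$.

We can therefore choose $r_2\in(0,r_0)$ such that $f$ maps $S^1\cap\overline D_{r_2}$ into an arc $J$ of a single smooth curve, where $J$ is so short that distances along it are at most twice Euclidean distances. If $G=\alpha_1\cup\alpha_2$ and $\overline D_{r_2}$ contains $1$ or $-1$, this uses $f(1)=p$, $f(-1)=q$, and the fact that the two curves coincide near these points.

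Let $r\le r_2$ with $\ell(r)<\infty$. Replace the part of the loop $f|_{\partial D_r}$ that comes from $S^1$ by the subarc of $J$ with the same ends. The new loop has length at most $3\ell(r)$, and it has the same winding numbers away from $J$. By the argument principle, the integral of these winding numbers is $e(r)$. The isoperimetric inequality for closed rectifiable curves and \eqref{length} now yield
\[
e(r)\le\frac{9\ell(r)^2}{4\pi}\le\pi r\,e'(r)
\]
for almost every $r\le r_2$. Hence $e(r)\le E(r/r_2)^{1/\pi}$. The mean value inequality for $|f'|^2$ then gives $|f'(\xi)|\le C(1-|\xi|)^{\frac1{2\pi}-1}$ whenever $1-|\xi|\le r_2/2$. To obtain the H\"older bound, join two points of $S^1$ at a small distance $\rho$ by two radial segments and an arc of $|\xi|=1-\rho$, and integrate this estimate.
\end{proof}

\begin{prop}\label{compact}
Let $\chi=s+\psi$ be admissible, and put $\chi_u=s+u\psi$. Then the set of $(z,w,u)\in\mathcal P\times[0,1]$ with $(z,w)\in\mathcal M(\chi_u)$ is compact.
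\end{prop}

\begin{proof}
Choose $\kappa>0$ with $\chi_u'\ge\kappa$ for all $u$. On $D(\xi_0,r)$ with $r\le\frac12$, the function $g=e^{i\chi_u}$ satisfies $|g|\le1+Cr$ and $|g'|\le C$, uniformly in $u$ and $\xi_0$. By \eqref{sup} and the bound on $\int_\D|h'|^2$ in Lemma \ref{energy},
\[
\int_{D(\xi_0,r)}|(gh)'|^2\le\int_\D|h'|^2+Cr.
\]
Together with \eqref{split} and Lemma \ref{energy}, this gives
\begin{equation}\label{local}
\int_{D(\xi_0,r)}\big(t|z'|^2+(1-t)|w'|^2\big)\le t|B|-\frac{\kappa t(1-t)}2\int_0^{2\pi}|z-w|^2\,ds+Cr.
\end{equation}
In particular $\int_{D(\xi_0,r)}|w'|^2\le\frac t{1-t}|B|+Cr$. By \eqref{area}, the right side is less than $A(\beta)$ for small $r$. Lemma \ref{holder} shows that the loops $w$ are bounded in $C^{1/(2\pi)}$.

We claim that $\int_0^{2\pi}|z-w|^2\,ds$ is bounded away from zero. If not, it tends to zero along a sequence $(z_n,w_n)$, and we may assume that $w_n$ converges uniformly to a loop $w$ in $\beta$. Then $z_n\to w$ in $L^2$. Since $w$ is continuous, it maps $[0,\pi]$ into $\alpha_1$ and $[\pi,2\pi]$ into $\alpha_2$. Thus $w(\pi)\in\alpha_1\cap\alpha_2\cap\beta$, which is impossible.

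By the claim and \eqref{local}, there is $\eta>0$ with $\int_{D(\xi_0,r)}|z'|^2\le|B|-\eta+Cr$. The least area of a bounded face of $\alpha_1\cup\alpha_2$ is $|B|$, so Lemma \ref{holder} also applies to the loops $z$.

The parametrizations of the three curves are uniformly locally bi-Lipschitz covering maps. Hence the lifts $\tau$ and $\sigma$ are bounded in $C^{1/(2\pi)}$, once $\sigma(0)$ is chosen in a fixed period. This space embeds compactly in $C^\nu$, and the set in question is closed.
\end{proof}

\section{Conformal Maps and Odd Degree}\label{degree}

We now solve the equation for $\chi_0(s)=s$ and deform the solutions. Let $P$ be the projection onto the negative Fourier modes, which is bounded on $C^\nu(S^1,\C)$ by Privalov's theorem \cite[Chapter 5]{Dur}. Let $\mathcal E$ be its image, regarded as a real Banach space. Then $\mathcal M(\chi_u)$ is the zero set of
\[
\Phi_u\colon\mathcal P\to\mathcal E^2,\qquad
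\Phi_u(z,w)=\Big(P\big(tz+(1-t)w\big),\ P\big(e^{-i\chi_u}(z-w)\big)\Big).
\]
This map is smooth in $(z,w,u)$, because postcomposition with a smooth function acts smoothly on $C^\nu$. Since $P(e^{-is}f)=e^{-is}(Pf+\hat f(0))$, a linear isomorphism of the target turns $\Phi_0$ into
\begin{equation}\label{model}
(z,w)\longmapsto\big(Pz,\ Pw,\ \hat z(0)-\hat w(0)\big)\in\mathcal E^2\times\C.
\end{equation}

\begin{lem}\label{fredholm}
At every point of $\mathcal P$, the derivatives of $\tau\mapsto Pz$ and $\sigma\mapsto Pw$ are surjective with one-dimensional kernels. Each $\Phi_u$ is a Fredholm map of index zero.
\end{lem}

\begin{proof}
Let $T\in C^\nu(S^1,S^1)$ have winding number $k\ge0$, and consider the operator $\rho\mapsto P(\rho T)$ on $C^\nu(S^1,\R)$. Write $T=e^{iks+i\operatorname{Im}H}$, where $H\in C^\nu$ extends holomorphically to $\D$, and set $\tilde\rho=\rho e^{-\operatorname{Re}H}$. Then $\rho T=\tilde\rho\,e^{iks}e^H$. For $f\in\mathcal E$, the equation $P(\rho T)=f$ holds exactly when $\tilde\rho\,e^{iks}-fe^{-H}$ has no negative modes. This prescribes the Fourier coefficients of the real function $\tilde\rho$ in degrees below $-k$. So the equation is always solvable, and $\tilde\rho$ is unique up to a real trigonometric polynomial of degree at most $k$.

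For $w$ we take $T=\beta'\circ\sigma$, which has $k=0$. For $z$ we take $T=\alpha_j'\circ\tau$ on the $j$th semicircle. This field is continuous, and is homotopic to the tangent field of $\partial B$, so $k=1$. Variations of $\tau$ must vanish at $s=0$ and $s=\pi$, and these are independent conditions on trigonometric polynomials of degree at most one. This proves the first statement. By \eqref{model}, $\Phi_0$ is Fredholm of index $1+1-2=0$.

Let $M$ be multiplication by the smooth function $e^{-iu\psi}$. The operators $PM(1-P)$ and $(1-P)MP$ are smoothing, hence compact, and the same is true for $M^{-1}$. So $PMP$ is Fredholm on $\mathcal E$, with parametrix $PM^{-1}P$. Moreover, $d\Phi_u$ differs from $(1\oplus PMP)\circ d\Phi_0$ by a compact operator. Thus $d\Phi_u$ is Fredholm, and its index is zero by continuity in $u$.
\end{proof}

\begin{lem}\label{odd}
The map $\Phi_0$ has an odd number of zeros, and its derivative is invertible at each of them.
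\end{lem}

\begin{proof}
By \eqref{model}, a zero is a pair that extends holomorphically to $\D$ with the same value at the center. By \eqref{wind} and the open mapping theorem, $w$ is constant and $z$ is a conformal map onto $B$. It sends $1$ to $p$ and $-1$ to $q$. Conversely, every such conformal map extends to a diffeomorphism $\overline\D\to\overline B$ by the Kellogg--Warschawski theorem \cite[Chapter 3]{Pom}, so its boundary loop has the form required in $\mathcal P$.

If $z_0$ is one of these maps, then all of them are given by
\[
z_\lambda(\xi)=z_0\Big(\frac{\xi+\lambda}{1+\lambda\xi}\Big),\qquad-1<\lambda<1.
\]
The value $z_0(\lambda)$ of $z_\lambda$ at the center traces the geodesic from $q$ to $p$ with non-zero speed. So the zeros of $\Phi_0$ correspond to the points where this geodesic meets $\beta$. By the fourth condition of Definition \ref{suitable}, their number is odd.

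At a zero, the two kernels in Lemma \ref{fredholm} are spanned by varying $\lambda$ and by moving the constant $w$ along $\beta$. The last component of \eqref{model} sends these variations to non-zero tangent vectors of the geodesic and of $\beta$. These vectors are independent by transversality, so $d\Phi_0$ is invertible.
\end{proof}

\begin{prop}\label{exist}
The set $\mathcal M(\chi)$ is non-empty for every admissible $\chi$.
\end{prop}

\begin{proof}
Suppose $\Phi_1$ has no zeros. The zero set $S$ of $\Phi\colon\mathcal P\times[0,1]\to\mathcal E^2$ is compact by Proposition \ref{compact}. By Lemma \ref{fredholm}, there is a finite-dimensional subspace $V\subset\mathcal E^2$ with $\operatorname{im}d\Phi_u+V=\mathcal E^2$ throughout an open neighborhood $W$ of $S$. Then $N=W\cap\Phi^{-1}(V)$ is a manifold of dimension $\dim V+1$, whose boundary lies over $u=0$ and $u=1$.

Choose an open neighborhood $N_0$ of $S$ in $N$ with compact closure in $N$. By Sard's theorem, there are arbitrarily small $y\in V$ that are regular values of $\Phi$ on both $N_0$ and $N_0\cap\partial N$. For small enough $y$, the set $N_0\cap\Phi^{-1}(y)$ is a compact one-manifold with no boundary points over $u=1$. By Lemma \ref{odd} it has an odd number of boundary points over $u=0$, which is a contradiction.
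\end{proof}

\section{Plane Graphs and Suitable Triples}\label{graphs}

Let $X\subset\C$ be the image of a continuous embedding of a finite graph that has $O$ as a minor. Then $X$ contains six disjoint trees, one for each vertex of $O$, joined by twelve edges in the pattern of $O$. Let $X_j$ be the union of the four trees and four edges that correspond to the $j$th equator. Each tree lies in two of these compact sets, and the interior of each joining edge lies in one. Hence
\begin{equation}\label{emptyX}
X_1\cap X_2\cap X_3=\emptyset.
\end{equation}

\begin{prop}\label{approx}
For every $\epsilon>0$, there is a suitable triple whose curves lie, in some order, in the open $\epsilon$-neighborhoods of $X_1$, $X_2$ and $X_3$.
\end{prop}

\begin{proof}
An embedding of a finite graph in the plane is a uniform limit of piecewise linear embeddings \cite[Chapter 6]{Moi}. Apply this to $X_1\cup X_2\cup X_3$. Surround the six polygonal trees by disjoint thin polygonal discs, each meeting the rest of the graph in initial segments of four edges. Inside each disc, replace the graph by four arcs issuing from a single point. The result is a polygonal embedding of $O$ whose $j$th equator lies in the $\epsilon$-neighborhood of $X_j$. All later changes will be small enough to preserve these inclusions.

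Since $O$ is $3$-connected, Whitney's theorem shows that its faces are the eight usual triangles. Any two equators therefore cross at two vertices, which are separated by the third equator. They divide the sphere into four \emph{bigons}, each having one side on either equator.

Among the bounded bigons of all three pairs, let $B$ be one of least area. Call its two equators $\alpha_1,\alpha_2$, its corners $p,q$, and the third equator $\beta$. Choose the labels so that $\alpha_1$ runs counterclockwise along $\partial B$ from $p$ to $q$. The curve $\alpha_1$ cuts the interior of $\beta$ into two bounded bigons, so
\[
A(\beta)\ge2|B|.
\]
Push a short piece of $\partial B$ slightly into $B$. Now $|B|$ is strictly smaller than $A(\beta)$ and than the areas of the other two bounded faces of $\alpha_1\cup\alpha_2$.

Near $p$, the set $\alpha_1\cup\alpha_2$ consists of four segments that belong alternately to the two curves. In a small disc about $p$, replace them by a diffeomorphic copy of the following model, matching the four ends. Let $k\colon\R\to\R$ be smooth, zero on $(-\infty,1]$, and positive on $(1,\infty)$. The two curves are the graphs $y=-k(x)$ and $y=-k(-x)$, and $B$ is the region $y>0$. The four ends of this model also alternate, so the replacement is possible. Do the same at $q$, and round off all remaining corners of the three curves.

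The set $\alpha_1\cup\alpha_2$ still has four faces bounded by Jordan curves, and the third condition of Definition \ref{suitable} now holds. If the changes are small, then the strict area inequalities persist, $\beta$ avoids $\alpha_1\cap\alpha_2$, and $\beta$ separates $p$ from $q$. Inequality \eqref{area} follows from $|B|<A(\beta)$ and $t\le\frac12$. Finally, by Sard's theorem, an arbitrarily small translation makes $\beta$ transverse to the geodesic of $B$ with ends $p$ and $q$.
\end{proof}

\section{The Octahedral Inscription Theorem}\label{final}

\begin{proof}[\textbf{Proof of Theorem \ref{smooth}}]
Suppose that $L_1$ and $\varphi_{-\theta}(L_2)$ are disjoint, and let $\delta>0$ be their Euclidean distance in the coordinates $(c,v)$. Given a small $\epsilon>0$, choose an admissible $\chi$ with
\[
|\chi|<\epsilon\ \text{ on }[\epsilon,\pi-\epsilon],\qquad
|\chi-\theta|<\epsilon\ \text{ on }[\pi+\epsilon,2\pi-\epsilon].
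\]
To find one, take a smooth function with these bounds such that $\chi'>0$ and $\chi(s)-s$ is $2\pi$-periodic, and approximate $\chi(s)-s$ in $C^1$ by a trigonometric polynomial.

Proposition \ref{exist} provides an element of $\mathcal M(\chi)$; let $(c,h)$ be its disc. For $\epsilon\le r\le1$, the arc $\D\cap\partial D(-1,r)$ has one end in each of the two intervals above. By \eqref{sup}, the map $(c,h)$ sends these ends within $C_0\epsilon$ of $L_1$ and of $\varphi_{-\theta}(L_2)$ respectively. If $4C_0\epsilon\le\delta$, the image of the arc thus has length at least $\delta/2$. The Cauchy--Schwarz inequality and Lemma \ref{energy} give
\[
\frac{\delta^2}{4\pi}\log\frac1\epsilon=\int_\epsilon^1\frac{(\delta/2)^2}{\pi r}\,dr\le\int_\D\big(|c'|^2+|h'|^2\big)\le\frac{|B|}{1-t}.
\]
This fails for small $\epsilon$.
\end{proof}

\begin{proof}[\textbf{Proof of Theorems \ref{main} and \ref{minor}}]
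Let $X$ be as in Section \ref{graphs}. Apply Proposition \ref{approx} with $\epsilon=1/n$, followed by Theorem \ref{smooth}. After passing to a subsequence and renumbering the $X_j$, we obtain points with $(\tilde z_n,\tilde w_n)=\varphi_\theta(z_n,w_n)$ that converge to
\[
z\in X_1,\qquad\tilde z\in X_2,\qquad w,\tilde w\in X_3.
\]
By continuity $(\tilde z,\tilde w)=\varphi_\theta(z,w)$, and by \eqref{emptyX} the four points do not all coincide. They are therefore the vertices of a type $(t,\theta)$ trapezoid with bases $z\tilde z$ and $w\tilde w$. This proves Theorem \ref{minor}. When the graph is $O$ itself, the sets $X_j$ are the curves $\gamma_j$, and we obtain Theorem \ref{main}.
\end{proof}

\begin{proof}[\textbf{Proof of Corollary \ref{examples}}]
Halin and Jung \cite{HJ} proved that a finite simple graph of minimum degree at least four has $K_5$ or $O$ as a minor. A planar graph has no $K_5$ minor, so the first case follows from Theorem \ref{minor}.

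In the grid, contract the middle edge of each of the four outer sides, and one edge at each of the four corners. This leaves a simple planar graph with eight vertices, all of degree four. Hence the grid also has $O$ as a minor.

The standard Sierpi\'nski carpet contains every point of $[0,1]^2$ with a coordinate in $\{0,\frac13,\frac23,1\}$. These points form the grid, so each embedding of the carpet restricts to an embedding of the grid.
\end{proof}

\end{document}
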